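# Hecke eigensheaves for GL_n with arbitrary ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every rank $n$ local system on a punctured curve is the eigenvalue of a nonzero perverse Hecke eigensheaf on a moduli stack of vector bundles with level structure. This holds for $\ell$-adic local systems with arbitrary wild ramification in every positive characteristic, and for complex connections with arbitrary irregular singularities. The level is the one predicted by the slopes. If the local system is irreducible, the eigensheaf is irreducible on each component.

## 1. Introduction

### 1.1. Results

Let $X$ be a smooth projective connected curve over an algebraically closed field $k$. We work in either of two settings.

* **(ét)** $k$ has characteristic $p>0$. Local systems are lisse $\overline{\mathbb Q}_\ell$-sheaves, with $\ell\neq p$. Slopes are the breaks in the upper numbering.
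* **(dR)** $k=\mathbb C$. Local systems are algebraic connections, slopes are the formal slopes, and "perverse sheaf" means holonomic $\mathcal D$-module.

Let $D=\sum_{x\in S}m_xx$ be an effective divisor with support $S\ne\emptyset$, and put $U=X-S$. If $X=\mathbb P^1$, assume $\deg D\ge2$. Let $\mathrm{Bun}_n(D)$ be the stack of rank $n$ bundles trivialised along $D$. Sheaves on stacks are constructible on every chart of finite type.

Geometric Satake attaches to each representation $\rho$ of $GL_n$ a Hecke functor $H_\rho$, which modifies bundles at a moving point of $U$. For the standard representation our convention is
$$H(A)(x,M)=R\Gamma\big(\{M'\supset M:\ M'/M\simeq\mathcal O_x\},\,A\big)[n-1],$$
where $\mathcal O_x$ is the skyscraper sheaf. A *Hecke eigensheaf* with eigenvalue $E$ is a perverse sheaf $A$ with isomorphisms
$$H_{\rho_1}\cdots H_{\rho_a}(A)\simeq E_{\rho_1}\boxtimes\dots\boxtimes E_{\rho_a}\boxtimes A .$$
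These must be natural in the $\rho_i$ and compatible with the unit, composition, permutations and fusion.

**Theorem A.** *Let $E$ be any rank $n$ local system on $U$ whose slopes at each $x\in S$ are at most $m_x-1$. There is a Hecke eigensheaf $A_E$ on $\mathrm{Bun}_n(D)$ with eigenvalue $E$, nonzero on every connected component. If $E$ is irreducible, then $A_E$ is irreducible on every connected component.*

Kamgarpour and Yi [KY, Conjecture 1] state as a core conjecture of the subject that every irreducible ramified local system has a nonzero perverse eigensheaf. They prove it for hypergeometric local systems. Every $E$ satisfies the hypothesis of Theorem A for large $D$, and the case $S=\emptyset$ is [FGV2, Ga]. So **the conjecture holds for $GL_n$**, in both settings.

**Corollary B.** *Every cuspidal automorphic representation of $GL_n$ over a global function field is, up to an unramified twist, generated by the trace function of a perverse Weil Hecke eigensheaf.*

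A cuspidal representation has a vector of principal level $D$ exactly when its parameter satisfies the slope condition of Theorem A (see (LL) below). In this sense the level in Theorem A is optimal.

**Corollary C.** *If $n$ is invertible in $k$, every $PGL_n$-local system on $U$ is the eigenvalue of a nonzero Hecke eigensheaf on $\mathrm{Bun}_{SL_n}(D)$, for some $D$ supported on $S$.*

### 1.2. Previous results

* Rank one is geometric class field theory; see [Gu].
* The unramified case for $GL_n$ is due to Drinfeld, Laumon, Frenkel–Gaitsgory–Vilonen and Gaitsgory [Dr1, La1, La2, FGV2, Ga]. For other groups see [GLC, GR].
* Tame unipotent monodromy was treated in rank two by Drinfeld [Dr2], and in rank three, for indecomposable monodromy, by Heinloth [He].
* The preprints [OAI] treat tame unipotent, Zariski-dense parameters over $\overline{\mathbb F}_p$ in genus at least two. They cover $SL_n$ with $p>n$, and other simply connected groups with one regular unipotent puncture.
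* Færgeman [Fæ] constructs eigen-$\mathcal D$-modules for irreducible regular singular connections, subject to local compatibilities stated there.
* For wild or irregular ramification in rank above one, perverse eigensheaves were known, to my knowledge, only for special families, mostly rigid ones on $\mathbb P^1$ [HNY, Yun, KY].

We use principal level structures. We do not recover the Borel level or the singular support statements of [OAI], and we do not prove uniqueness.

### 1.3. Method

Laumon builds a candidate eigensheaf by alternating Fourier transforms with extensions across zero sections. Controlling these extensions requires the vanishing theorem of [Ga]. We prescribe the value of each section along $D$. The open embeddings then become closed embeddings, so the construction preserves perversity and irreducibility with no vanishing theorem (§3).

Descent to $\mathrm{Bun}_n(D)$ means that one further Fourier transform has small support. Since this transform is perverse, it suffices to show that certain Euler characteristics vanish. These depend only on the rank and the wild ramification of $E$. We may therefore replace $E$ by a local system over a finite field and use Lafforgue's theorem (§§4–6).

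The use of Euler characteristics to compare different local systems goes back to [FGV2]. The proof of the Hecke property in §7 adapts [FGV2, §8]. The local vectors of §4 are variants of Howe vectors and of Raskin's adolescent Whittaker construction [Ra].

## 2. Results used

We write $e^f$ for the pullback by $f$ of the Artin–Schreier sheaf of a fixed character $\psi$, or of the exponential $\mathcal D$-module. We write $\int$ for compactly supported cohomology or direct image. Tate twists are suppressed, and operations on holonomic complexes are normalised as for sheaves. Facts (F) and (L1)–(L3) hold in both settings.

**(F)** [La3] The Fourier transform on a vector bundle $\mathbf V$ is an equivalence on perverse sheaves. Its $!$ and $*$ versions agree. The transform of $\mathcal F$ is supported on the annihilator of a subbundle $\mathbf W$ if and only if $\mathcal F$ is pulled back from $\mathbf V/\mathbf W$.

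**(L1)** [La1] Let $\mathcal C_0^d$ be the stack of torsion sheaves of length $d$ on $U$. It is smooth of dimension $0$, and the stack of complete flags of such sheaves is small over it. Let $\mathcal S$ be the direct image of the constant sheaf from the flag stack to $\mathcal C^d_0\times_{U^{(d)}}U^d$. It is an intersection complex, hence $S_d$-equivariant. Laumon's sheaf on $\mathcal C^d_0$ is
$$\mathcal L_E=\big(\mathrm{pr}_{1*}(\mathcal S\otimes E^{\boxtimes d})\big)^{S_d}.$$
It is the intermediate extension of the local system with fibre $\bigotimes E_{x_i}$ on the multiplicity-free locus. It factorises over disjoint supports.

In particular, $\mathcal L_E$ is simple if $E$ is irreducible. In general, filtering $E$ shows that all simple constituents of $\mathcal L_E$ have full support.

**(L2)** [La1, §4] Integration over the stack of extensions of $\Theta''$ by $\Theta'$ gives an isomorphism, in families,
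$$\int_{\mathcal Ext(\Theta'',\Theta')}\mathcal L_E\simeq\mathcal L_E(\Theta')\otimes\mathcal L_E(\Theta'').$$
For disjoint supports it is the factorisation isomorphism.

**(L3)** (Casselman–Shalika formula; [FGKV, §§4–5], [FGV1], [FGV2, §4].) Let $O$ be the completed local ring at $v\in U$, with uniformiser $\varpi$ and fraction field $F_v$. Let $N$ be the upper unitriangular group, and put $\mathrm{res}(u)=\sum_i\mathrm{Res}(u_{i,i+1}d\varpi)$. Let $\Lambda=u_0\varpi^{-\mu}O^n$, with $u_0\in N(F_v)$ and $\mu\in\mathbb Z^n$. Then
$$\int_{\{u\in N(F_v)/N(O)\,:\ uO^n\subset\Lambda\}}\mathcal L_E(\Lambda/uO^n)\otimes e^{\mathrm{res}(u)}$$
vanishes unless $0\le\mu_1\le\dots\le\mu_n$. In that case it is, up to shift, the Schur functor $S^\mu E_v$ of the partition $(\mu_n,\dots,\mu_1)$. Over a finite field the corresponding sum of traces is
$$\psi(\mathrm{res}\,u_0)\,q_v^{\sum(n-i)\mu_i}\,\mathrm{tr}(\mathrm{Fr}_v,S^\mu E_v).\tag{1}$$
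For arbitrary $\mu_1\le\dots\le\mu_n$, expression (1) is the value at $u_0\varpi^{-\mu}$ of the spherical Whittaker function of $\pi(E_v^\vee)\otimes|\det|^{(n-1)/2}$. That function vanishes for other $\mu$.

**(LL)** [Laf, VI.9 and VII.5] Up to unramified twists, irreducible rank $n$ local systems on open subsets of a curve over $\mathbb F_q$ correspond to cuspidal representations of $GL_n$. The correspondence is compatible with local Langlands at all places.

The depth of a local representation equals the largest slope of its parameter [ABPS]. Hence, for $m\ge1$, it has a vector fixed by the principal congruence subgroup $K(m)$ exactly when all slopes are at most $m-1$.

**(DI)** (Deligne–Illusie [Il, §2].) In setting (ét), let $Y$ be a normal connected variety with a normal compactification $\overline Y$. The Euler characteristic $\chi_c$ of a virtual local system on $Y$ depends only on its traces at the pro-$p$ elements, including $1$, of the inertia groups at points of $\overline Y$.

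## 3. The framed Fourier tower

Put $L=\Omega_X(D)$, so that $\deg L\ge0$. Put $\mathcal V_r=L^{r-1}\oplus\dots\oplus L\oplus\mathcal O$.

Let $\mathcal C_r$ be the stack of coherent sheaves $M$ of generic rank $r$, locally free near $D$, with a *framing* $\mathcal V_r|_D\simeq M|_D$. We write $d=\deg M-\deg\mathcal V_r$. A trivialisation of $L|_D$ identifies $\mathrm{Bun}_n(D)$ with the locally free locus $\mathrm{Bun}\subset\mathcal C_n$.

For $r\ge1$, let $\mathcal A_r$ classify pairs $(M,s)$, where $M\in\mathcal C_r$ and $s:L^{r-1}\to M$ restricts on $D$ to the inclusion of the first summand. Such an $s$ is automatically injective. Its cokernel defines a map $\mathcal A_r\to\mathcal C_{r-1}$.

The fibre of $\mathcal A_{r+1}\to\mathcal C_r$ over $M$ classifies extensions of $M$ by $L^r$ with a splitting over $D$. Equivalently, it classifies extensions of $M$ by $L^r(-D)=L^{r-1}\otimes\Omega_X$. Serre duality therefore gives a function $\beta$ on $\mathcal A_r\times_{\mathcal C_r}\mathcal A_{r+1}$. Define
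$$\mathsf F_r(\mathcal F)=\mathrm{pr}_{2!}(\mathrm{pr}_1^*\mathcal F\otimes e^\beta)\,[\chi(M\otimes L^{1-r})].$$
Let $\mathsf F_0$ be pullback along the rank $d$ vector bundle $\mathcal A_1\to\mathcal C_0$, shifted by $[d]$. Put $\Phi=\mathsf F_{n-1}\cdots\mathsf F_0$.

**Proposition 1.** *The functor $\Phi$ is exact on perverse sheaves and sends simple objects to simple objects. It commutes with Verdier duality, up to replacing $e^f$ by $e^{-f}$. If $\mathcal F$ is simple with full support on $\mathcal C_0^d$, then $\Phi(\mathcal F)$ is nonzero over $\mathrm{Bun}$.*

*Proof.* The first three properties are clear for $\mathsf F_0$. Let $r\ge1$, and work over a quasi-compact open substack of $\mathcal C_r$. For $b\gg0$, the spaces $\mathbf V=\mathrm{Hom}(L^{r-1}(-bD),M)$ form a vector bundle.

The inclusion $i:\mathcal A_r\to\mathbf V$ is a *closed* immersion, because its image is defined by prescribing a restriction to $(b+1)D$.

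The dual bundle $\mathbf V^\vee$ classifies extensions of $M$ by $L^r$ with a splitting over $(b+1)D$. Restricting the splitting to $D$ gives an affine-space bundle $\sigma:\mathbf V^\vee\to\mathcal A_{r+1}$ of rank $rb\deg D$. By base change,
$$\sigma^*\mathsf F_r(\mathcal F)[rb\deg D]\simeq\mathrm{Four}(i_*\mathcal F).$$
So (F) gives exactness and preservation of simplicity. It also shows that the natural map from $\mathsf F_r$ to its $*$ version is an isomorphism, which gives the duality statement.

If $\mathcal F$ has full support, then $\mathsf F_0\mathcal F$ has a nonzero stalk over a line bundle. By Fourier inversion, a nonzero stalk over $M\in\mathcal C_r$ produces a nonzero stalk of the transform at some extension of $M$ by $L^r$. This extension is locally free if $M$ is. ∎

A *flag* in $M\in\mathcal C_n$ is a chain $0=J_0\subset\dots\subset J_n=J\subset M$ with isomorphisms $J_i/J_{i-1}\simeq L^{n-i}$. We require that on $D$ these data agree, under the framing, with the standard ones for $\mathcal V_n$.

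Each $J_{i+1}/J_{i-1}$ is split over $D$, so it has a class in $H^1(X,\Omega_X)=k$. Let $h(J)$ be the sum of these $n-1$ classes. The stack of flags is $\mathcal A_1\times_{\mathcal C_1}\dots\times_{\mathcal C_{n-1}}\mathcal A_n$. Base change gives, in families,
$$\Phi(\mathcal F)(M,s)=\int_{\{J\subset M\,:\ J_1=s\}}\mathcal F(M/J)\otimes e^{h(J)}\,[nd+c_0],\tag{2}$$
where $c_0$ is independent of $d$.

Put $\mathcal K_E=\Phi(\mathcal L_E)$. This is a perverse sheaf on $\mathcal A_n$.

## 4. Whittaker functions

### 4.1. Flags and adeles

In this subsection the ground field may also be finite. Let $F$ be the function field and $\mathbb A$ its adeles. Let $G=GL(\mathcal V_n)$, let $N\subset G$ be the upper unitriangular subgroup, and let $P$ be the stabiliser of the inclusion $e_1$ of the first summand.

For $u\in N(\mathbb A)$, the entries $u_{i,i+1}$ are adelic $1$-forms. Let $\mathrm{res}(u)$ be the sum of all their residues. We trivialise $L$ at each place $v$, so that $G(O_v)=GL_n(O_v)$. Put $m_v=0$ for $v\notin S$, and $K(D)=\prod_vK_v(m_v)$.

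An element $g\in G(\mathbb A)$ defines a framed bundle $M_g$ with lattices $g_vO_v^n$. This identifies framed bundles with $G(F)\backslash G(\mathbb A)/K(D)$.

The generic fibres of flags with $J_1=e_1$, including their graded trivialisations, are indexed by elements of $N(F)\backslash P(F)$. The flags in $M_g$ with standard generic fibre are the $J=M_u$, where $u\in N(\mathbb A)/(N(\mathbb A)\cap K(D))$ satisfies
$$u_vO_v^n\subset g_vO_v^n\quad(v\notin S),\qquad g_v\in u_vK_v(m_v)\quad(v\in S).\tag{3}$$
For these flags $h(J)=\mathrm{res}(u)$, with the appropriate sign convention for $H^1(\Omega_X)=k$.

Over a finite field put $\Psi=\psi\circ\mathrm{res}$. Locally $\Psi(u)=\psi_v(\sum u_{i,i+1})$, where $\psi_v$ is trivial on $\mathfrak p_v^{m_v}$ but not on $\mathfrak p_v^{m_v-1}$.

### 4.2. A local lemma

Fix a place $v$ of a curve over a finite field, and drop $v$ from the notation. Let $w$ be the function supported on $NK(m)$ with $w(u\kappa)=\Psi(u)$.

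**Lemma 2.** *Let $\pi$ be an irreducible generic representation of $GL_n(F_v)$.*

*(a) If $m\ge1$ and $\pi^{K(m)}\ne0$, then $\pi$ has a $K(m)$-invariant $\Psi$-Whittaker function $W$ with $W|_P=w|_P$.*

*(b) If $m=0$ and $\pi^{K(1)}\neq0$, then $\pi$ has a $K(n)P(O)$-invariant $\Psi$-Whittaker function $W$ with $W|_P=w|_P$.*

*Proof.* (a) Let $\lambda$ be the Whittaker functional. We first show that $\lambda$ is nonzero on $\pi^{K(m)}$.

By the Iwasawa decomposition, $\lambda(\varpi^\mu z)\neq0$ for some $\mu\in\mathbb Z^n$ and $z\in\pi^{K(m)}$. Invariance under $N\cap K(m)$ forces $\mu_1\ge\dots\ge\mu_n$. Choose $(\mu,z)$ with $\mu_1-\mu_n$ minimal.

Suppose that $\mu_i>\mu_{i+1}$. Let $R$ be the group of block unipotent matrices of type $(i,n-i)$ whose upper right block has entries in $\mathfrak p^{m-1}$. Let $z'$ be the average of $z$ over $R$. Since $\Psi$ is trivial on $\varpi^\mu R\varpi^{-\mu}$, we have $\lambda(\varpi^\mu z')\ne0$.

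Put $t=\mathrm{diag}(\varpi I_i,I_{n-i})$. Then $t^{-1}K(m)t\subset RK(m)$, so $tz'$ is fixed by $K(m)$. Now $\lambda(\varpi^\mu t^{-1}\cdot tz')\neq0$, which contradicts minimality. Thus $\mu$ is central, and $\lambda(z)\ne0$.

Average $z$ over $N(O)$ against $\Psi^{-1}$, and rescale. We obtain a Whittaker function with $W(1)=1$ and
$$W(ugu'\kappa)=\Psi(uu')W(g)\qquad(u\in N,\ u'\in N(O),\ \kappa\in K(m)).$$

It remains to show that any function with this equivariance vanishes on $P\setminus NK(m)$. Suppose $W(\mathrm{diag}(1,g))\ne0$, with $g\in GL_{n-1}$. Move an integral unipotent matrix with first row $(1,b)$ from the right to the left. This gives
$$\psi_v\big(b\,(g^{-1}e_1-e_1)\big)=1\quad\text{for all }b\in O^{n-1}.$$
Hence $g^{-1}e_1\equiv e_1\pmod{\mathfrak p^m}$, so $g\in P_{n-1}K(m)$. The function $g\mapsto W(\mathrm{diag}(1,g))$ has the same equivariance on $GL_{n-1}$. Induction on $n$ finishes the proof.

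(b) Put $t=\mathrm{diag}(\varpi^{n-1},\dots,\varpi,1)$. Apply (a), with $m=1$, to the character $u\mapsto\Psi(t^{-1}ut)$, and call the result $W'$. Then $W''(g)=W'(tgt^{-1})$ is a $\Psi$-Whittaker function of $\pi$. It is invariant under $t^{-1}K(1)t$, which contains $K(n)$.

The lower triangular part of $t^{-1}K(1)t$ lies in $GL_n(O)$. Therefore $W''|_P$ is $w|_P$ times the characteristic function of an open set containing $1$. Its average over $P(O)$ is a positive multiple of the required function. ∎

### 4.3. The trace function

**Proposition 3.** *Let $X$, $D$ and a finite set $T\subset U$ be defined over $\mathbb F_q$. Let $E'$ be an irreducible rank $n$ local system on $U-T$ over $\mathbb F_q$. Assume it is tame at $T$ and has slopes at most $m_x-1$ at each $x\in S$. For a framed bundle $M$ and $(M,s)\in\mathcal A_n(\mathbb F_q)$, put*
$$t(M,s)=\sum_J\psi(h(J))\,\mathrm{tr}\big(\mathrm{Fr},\mathcal L_{E'}(M/J)\big).$$
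*Here $J$ runs over flags with $J_1=s$ and $M/J$ supported on $U-T$. Then $t(M,s)$ depends only on $M$ and $s|_{nT}$.*

*Proof.* If $s$ vanishes at a point of $T$, the sum is empty. Otherwise we can write $(M,s)\simeq(M_g,e_1)$, with $g_v\in P(F_v)$ for all $v\in S\cup T$.

Let $\Pi$ be the cuspidal representation attached to $E'^\vee$, twisted by $|\det|^{(n-1)/2}$. Define a Whittaker function $W=\bigotimes W_v$ of $\Pi$ using Lemma 2(a) at $S$, Lemma 2(b) at $T$, and the spherical function elsewhere. The lemma applies by (LL).

Group the flags by their generic fibres $\gamma\in N(F)\backslash P(F)$. By (3), the contribution of $\gamma$ is a product of local factors.

* At $v\in S\cup T$ the factor is $w_v(\gamma g_v)=W_v(\gamma g_v)$.
* At any other $v$ it is $W_v(\gamma g_v)$, by (L3). The condition $\mu_1\ge0$ holds because $s$ is regular.

Hence
$$t(M,s)=\sum_{\gamma\in N(F)\backslash P(F)}W(\gamma g)=\varphi(g),\tag{4}$$
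where $\varphi\in\Pi$ is the cusp form with Whittaker function $W$. The last equality is the Fourier expansion of Shalika and Piatetski-Shapiro; see [FGKV, §2].

Suppose $s'\equiv s \pmod{nT}$, and choose $g'$ for $(M,s')$ in the same way. Then $g'\in G(F)g\kappa$, where $\kappa\in K(D)$ and $\kappa_ve_1\equiv e_1\pmod{\mathfrak p_v^n}$ for $v\in T$. The congruence says that $\kappa_v\in K_v(n)P(O_v)$. So $\varphi(g')=\varphi(g)$. ∎

## 5. Descent

### 5.1. Reduction to Euler characteristics

Fix $a\gg0$. Let $\mathcal C^+\subset\mathcal C_n$ be the open substack where $H^1(M(-aD))=0$. Let $\mathrm{Bun}^+$ be its locally free locus, and $\mathcal A^+$ its preimage in $\mathcal A_n$. We take $a$ so large that on $\mathcal C^+$
$$\mathrm{Ext}^1(L^{n-1}(D+Z),M)=0\quad\text{for every divisor $Z$ of degree at most }6n.\tag{5}$$
The stack $\mathcal C^+$ is stable under enlarging $M$ by a torsion sheaf supported on $U$.

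On $\mathcal C^+$ we have vector bundles
$$\mathbf V=\mathrm{Hom}(L^{n-1},M)\ \supset\ \mathbf W=\mathrm{Hom}(L^{n-1}(D),M).$$
The stack $\mathcal A^+$ is closed in $\mathbf V$, and $\pi:\mathcal A^+\to\mathcal C^+$ is a $\mathbf W$-torsor. For a set $T\subset U$ of three points, put $\mathbf W_T=\mathrm{Hom}(L^{n-1}(D+nT),M)$. Over $\mathrm{Bun}^+$ this is a subbundle of $\mathbf W$.

Fix $M\in\mathrm{Bun}^+(k)$ and $\xi\in\mathbf V_M^\vee$. Let $Q$ be the variety of flags $J\subset M$ with $M/J$ supported on $U-T$. Let $f=h+\xi(s)$, where $s$ is the first step of the flag. Put
$$\varepsilon(E)=\chi_c\big(Q,\ \mathcal L_E(M/J)\otimes e^f\big).$$

**Proposition 4.** *Let $E$ be as in Theorem A. If $\xi$ is nonzero on $\mathbf W_T$, then $\varepsilon(E)=0$.*

We first derive the descent statement from this.

**Theorem 5.** *There is a perverse sheaf $A$ on $\mathcal C^+$ with $\mathcal K_E|_{\mathcal A^+}\simeq\pi^*A[\operatorname{rk}\mathbf W]$.*

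*Proof.* Write a hat for the Fourier transform along $\mathbf V$. Let $j$ be the inclusion into $\mathcal C_0$ of the torsion sheaves supported away from $T$. It is an affine open immersion. So $j_!j^*\mathcal L_E$ is perverse, and it surjects onto $\mathcal L_E$ by (L1).

By Proposition 1, $\widehat{\Phi(j_!j^*\mathcal L_E)}$ is perverse and surjects onto $\widehat{\mathcal K_E}$. By (2), its stalk at $(M,\xi)$ has Euler characteristic $\pm\varepsilon(E)$.

A nonzero perverse sheaf has nonzero stalk Euler characteristic at a general point of its support. So Proposition 4 shows that, over $\mathrm{Bun}^+$, both transforms are supported on $\mathbf W_T^\perp$. For disjoint $T$ and $T'$, condition (5) gives $\mathbf W_T+\mathbf W_{T'}=\mathbf W$. Hence $\widehat{\mathcal K_E}$ is supported on $\mathbf W^\perp$ over $\mathrm{Bun}^+$.

By (L1) and Proposition 1, every simple constituent of $\mathcal K_E$ is nonzero over $\mathrm{Bun}$. Its support is irreducible. So if it is nonzero over $\mathcal C^+$, it is nonzero over $\mathrm{Bun}^+$. Its transform is then simple, and a dense open part of the support of the transform lies in the closed substack $\mathbf W^\perp$.

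Thus $\widehat{\mathcal K_E}$ is supported on $\mathbf W^\perp$ over all of $\mathcal C^+$. Now apply (F), using $\mathcal A^+/\mathbf W=\mathcal C^+$. ∎

For the rest of this section we are in setting (ét).

### 5.2. Only wild ramification matters

Put $U'=U-T$. Let $\mathcal R$ be the compactly supported direct image of $\mathcal S\otimes e^f$ from $Q\times_{U^{(d)}}U^d$ to $U'^d$. It is $S_d$-equivariant and independent of $E$. The projection formula gives
$$\varepsilon(E)=\chi\Big(R\Gamma_c(U'^d,E^{\boxtimes d}\otimes\mathcal R)^{S_d}\Big).\tag{6}$$
We use (6) to define $\varepsilon$ also for a virtual local system on $U'$, represented as $E_0\oplus E_1[-1]$.

**Lemma 6.** *The number $\varepsilon(E)$ depends only on the virtual characters of $E$ on the wild inertia groups at $S\cup T$.*

*Proof.* Put $\mathcal G=(\mathrm{sym}_*(E^{\boxtimes d}\otimes\mathcal R))^{S_d}$. Stratify $U'^{(d)}$ by smooth connected varieties $Y$ on which $\mathcal G$ is lisse, for both of the virtual systems being compared. Let $\overline Y$ be the normalisation of the closure of $Y$ in $X^{(d)}$.

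Let $\gamma\in\mathrm{Aut}(\overline{k(Y)}/k(Y))$ be a pro-$p$ element of an inertia group at a point of $\overline Y$. Then
$$\mathrm{tr}(\gamma,\mathcal G)=\frac1{d!}\sum_{w\in S_d}\ \sum_{w\gamma\underline x=\underline x}\mathrm{tr}(w\gamma,E^{\boxtimes d}_{\underline x})\,\mathrm{tr}(w\gamma,\mathcal R_{\underline x}).$$
Here $\underline x=(x_i)$ runs over the lifts to $U'^d$ of the geometric generic point of $Y$.

The first trace is a product over the cycles of $w$. A cycle of length $c$ through $i$ contributes the virtual trace $\mathrm{tr}(\gamma^c,E_{x_i})$.

Since $X^d\to X^{(d)}$ is finite, $x_i$ extends to a map to $X$ from the normalisation of $\overline Y$ in $\overline{k(Y)}$. So $\gamma^c$ acts on $E_{x_i}$ through a pro-$p$ element of an inertia group of $X$. Such an element is trivial or lies in wild inertia at $S\cup T$. Thus $\mathrm{tr}(\gamma,\mathcal G)$ depends only on the stated characters. Apply (DI) on each $Y$. ∎

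### 5.3. Arithmetic local systems with prescribed wild ramification

**Lemma 7.** *Let $k=\overline{\mathbb F}_p$. For each $x\in S$, let $\omega_x$ be an $n$-dimensional representation of wild inertia with finite image. Assume its isomorphism class is invariant under inertia.*

*Then there is an irreducible rank $n$ local system $E'$ on $U-T$, defined over a finite field, which is tame at $T$ and restricts to $\omega_x$ at each $x\in S$.*

*If each $\omega_x$ has slopes at most $m_x-1$, and $\xi$ is nonzero on $\mathbf W_T$, then $\varepsilon(E')=0$.*

*Proof.* The representation $\omega_x$ factors through the wild subgroup of a finite quotient of inertia. It extends to that finite group, because the quotient by the wild subgroup is cyclic. Indeed, each irreducible constituent extends to its stabiliser, and one induces from there.

Choose $q>2$ so large that all data are defined over $\mathbb F_q$, all points of $S\cup T$ are rational, and each $\omega_x$ extends to a finite-image representation $\rho_x$ of the local Galois group.

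By [BK], every Bernstein component of $GL_n(F_v)$ has a type $(\mathsf J_v,\lambda_v)$, and we may take $\mathsf J_v\subset GL_n(O_v)$. An irreducible representation contains $\lambda_v$ exactly when it belongs to that component. Write $T=\{y_1,y_2,y_3\}$, and choose pairs $(\mathsf J_v,\lambda_v)$ as follows.

* At $x\in S$, take a type for the component with parameter $\rho_x$.
* At $y_1$, take a cuspidal representation of $GL_n(\mathbb F_q)$, inflated to $GL_n(O_{y_1})$.
* At $y_2$, take a type for the principal series $(\theta,1,\dots,1)$, where $\theta$ is tame and ramified.
* At $y_3$, take the trivial representation of $K(1)$.
* Elsewhere, take the trivial representation of $GL_n(O_v)$.

Let $\phi$ be the character of $\bigotimes\lambda_v$, extended by zero to $GL_n(\mathbb A)$. Let $z$ be a central idele of nonzero degree. Consider the function
$$g\longmapsto\sum_{\gamma\in GL_n(F)z^{\mathbb Z}}\phi(\gamma g).$$
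At $g=1$, a contributing $\gamma$ lies in $GL_n(\mathbb F_q)$ and is congruent to $1$ at $y_3$. So $\gamma=1$, and the function is nonzero. It is $\bigotimes\lambda_v$-isotypic, and it is cuspidal by the choice at $y_1$.

Hence some cuspidal representation contains every $\lambda_v$. By (LL), its parameter $E'$ has the required ramification.

Suppose $E'$ were geometrically reducible. Clifford theory would give $E'\simeq E'\otimes\eta$ for a nontrivial character $\eta$ of $\mathrm{Gal}(k/\mathbb F_q)$. The semisimplification of $E'$ at $y_2$ contains exactly one ramified character, so $\eta$ is trivial at $y_2$. Since $y_2$ is rational, $\eta=1$, a contradiction.

For the last assertion, apply Proposition 3 over each $\mathbb F_{q^r}$. The trace of the $r$-th power of Frobenius on $\int_Q\mathcal L_{E'}\otimes e^f$ is
$$\sum_st(M,s)\,\psi(\xi(s)).$$
This is zero, because $t(M,\cdot)$ is invariant under $\mathbf W_T$. As this holds for all $r\ge1$, the Frobenius eigenvalues in even and odd degrees cancel. So $\varepsilon(E')=0$. ∎

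### 5.4. Proof of Proposition 4 in setting (ét)

Choose a lattice in $E$, and let $\Gamma$ be the finite monodromy group of its reduction. By Brauer's theorem, the Brauer character of the reduction lifts to a virtual character of $\Gamma$. Let $E^\flat$ be the resulting virtual local system.

Since $p\ne\ell$, the systems $E^\flat$ and $E$ have the same characters on wild inertia. So $\varepsilon(E)=\varepsilon(E^\flat)$ by Lemma 6.

Spread out $X,D,T,M,\xi$ and the compactified $\Gamma$-cover over an integral scheme of finite type over $\mathbb F_p$. After shrinking the base, we may assume the following.

* The inertia subgroups of $\Gamma$ and their ramification filtrations are constant.
* The hypotheses on $M$ and $\xi$ hold in every fibre.
* The number (6) for $E^\flat$ is constant, by constructibility and base change.

Specialise to an $\overline{\mathbb F}_p$-point. There the wild inertia characters of $E^\flat$ are still those of genuine $n$-dimensional representations, with slopes at most $m_x-1$. Lemmas 6 and 7 give $\varepsilon(E^\flat)=\varepsilon(E')=0$. ∎

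## 6. Proof of Proposition 4 in setting (dR)

We compare with large characteristic. Let $Y$ be smooth, with a smooth compactification whose boundary $\partial=\bigcup\partial_i$ has simple normal crossings. Put $\partial_i^\circ=\partial_i-\bigcup_{j\ne i}\partial_j$. We use the index formula
$$\chi_c(Y,\mathcal N)=\operatorname{rk}\mathcal N\cdot\chi_c(Y)-\sum_ir_i\,\chi_c(\partial_i^\circ)\tag{7}$$
in two cases.

1. $\mathcal N$ is a complex connection with good formal structure, and $r_i$ is its irregularity along $\partial_i$. This is [KT, Theorem 4.2], applied to the dual connection. Good formal structure is achieved after blowing up the boundary [Mo].
2. $\mathcal N$ is an $\ell$-adic sheaf of rank one, and $r_i$ is its Swan conductor. Étale locally along $\partial$, it is trivial or equal to $e^{u/t}$, where $u$ is a unit and $t$ is a boundary monomial with exponents less than $p$. This is Kato's formula for clean sheaves [Sa, §3]. The residue splits the refined Swan conductor, which reduces the term for $\partial_i$ to the one in (7).

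For connections, (7) implies that $\chi_c$ is multiplied by the degree under a finite étale cover. In characteristic $p$, (DI) gives the same for Galois covers of degree prime to $p$.

**The computation over $\mathbb C$.** Choose a cyclic cover $\tilde X\to X$ of degree $n!$, étale over $U-T$ and totally ramified over $S$. By the Levelt–Turrittin theorem, the pullback of $E$ has $n$ exponential factors at the point above each $x\in S$, counted with multiplicity. These are polar parts $\phi_{x,1},\dots,\phi_{x,n}$ of order at most $n!(m_x-1)$. They are permuted by the covering group. Write $\phi_j=(\phi_{x,j})_{x\in S}$.

Stratify $Q$ by smooth connected varieties. Over each stratum choose a finite étale Galois cover $Y$, arranging the following.

* The support of $M/J$ is given by maps $x_1,\dots,x_d:Y\to\tilde X$. Any two of them are equal or have everywhere distinct images in $X$.
* The pullback of $\mathcal S$ to $Y$ has lisse cohomology.

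Let $\Sigma\subset S_d$ be the stabiliser of $(x_i)$. The integrand defining $\varepsilon(E)$ pulls back to
$$\mathcal N_E=\Big(\bigotimes_ix_i^*E\otimes\mathcal S\Big)^\Sigma\otimes e^f .$$

Choose a compactification of $Y$ as above, such that the $x_i$ extend to it and the cohomology sheaves of $\mathcal N_E$ have good formal structure. For $\mathbf j\in\{1,\dots,n\}^d$ put
$$f_{\mathbf j}=f+\sum_ix_i^*\phi_{j_i}\in H^0(\mathcal O(*\partial)/\mathcal O).$$
Blow up further to make the fractional ideals $\mathcal O+\mathcal Of_{\mathbf j}$ invertible. Then each $f_{\mathbf j}$ is locally zero or a unit divided by a monomial. Let $r_{i,\mathbf j}$ be its pole order along $\partial_i$.

Let $a_{\mathbf j}$ be the virtual rank of the invariants in $\mathcal S|_Y$ of the stabiliser of $\mathbf j$ in $\Sigma$. The complex $\mathcal S$ is regular. So at the generic point of each $\partial_i$, the exponential factors of $\mathcal N_E$ are the $f_{\mathbf j}$, with multiplicity $a_{\mathbf j}$ for each $\Sigma$-orbit. Case 1 of (7) gives
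$$\chi_c(Y,\mathcal N_E)=\sum_{\mathbf j\bmod\Sigma}a_{\mathbf j}\Big(\chi_c(Y)-\sum_ir_{i,\mathbf j}\,\chi_c(\partial_i^\circ)\Big).\tag{8}$$

**The computation in characteristic $p$.** Spread out all the varieties, maps and polar parts, together with $M$ and $\xi$, over a finitely generated subring of $\mathbb C$. Specialise to a sufficiently general $\overline{\mathbb F}_p$-point, with $p$ larger than all covering degrees and pole orders.

The integers on the right of (8) are unchanged, where $a_{\mathbf j}$ is now computed from the $\ell$-adic $\mathcal S$. This $\mathcal S$ is tame on $Y$ by Abhyankar's lemma.

The representations $\omega_x=\bigoplus_je^{\phi_{x,j}}$ of wild inertia are invariant under inertia and have slopes at most $m_x-1$. Lemma 7 gives a local system $E'$ with these restrictions and with $\varepsilon(E')=0$.

Since $H^2(\tilde X,\mathbb Z/p)=0$, there is an Artin–Schreier sheaf $\mathcal E_j$ with polar parts $\phi_j$ and no other ramification on $\tilde X$. By (DI), the number $\chi_c(Y,\mathcal N_{E'})$ is unchanged if we replace the pullback of $E'$ by $\bigoplus\mathcal E_j$. We may likewise replace the tame factors by their ranks.

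Case 2 of (7) now shows that $\chi_c(Y,\mathcal N_{E'})$ is also given by (8). Divide by the covering degrees and sum over the strata. We obtain $\varepsilon(E)=\varepsilon(E')=0$. ∎

## 7. The Hecke property

We return to both settings. Let $A$ be the sheaf of Theorem 5.

### 7.1. Integration over all extensions

Let $\mathcal H\to U\times\mathrm{Bun}^+$ be the rank $n$ vector bundle with fibre $\mathrm{Ext}^1(\mathcal O_x,M)$. Let $b:\mathcal H\to\mathcal C^+$ send a class $\eta$ to its middle term $M_\eta$.

The stack $\mathcal H$ is a $\mathbb G_m$-torsor over an open part of the relative Quot scheme of length one quotients. Since $\mathrm{Ext}^1(M,\mathcal O_x)=0$, the map $b$ is smooth of relative dimension $n+1$.

Let $I(A)$ be the integral of $b^*A$ along the fibres of $\mathcal H$. Let $I^\circ(A)$ be the integral over $\eta\neq0$.

**Lemma 8.** *There is a canonical isomorphism $I(A)[n+1]\simeq E\boxtimes A$.*

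*Proof.* Pullback along the affine-space bundle $\pi$ is fully faithful, and $\operatorname{rk}\mathbf W$ increases by one with $d$. So it suffices to construct, in families, an isomorphism
$$\int_\eta\mathcal K_E(M_\eta,s)\simeq E_x\otimes\mathcal K_E(M,s)[-n].\tag{9}$$
By (2), the left side is an integral over pairs $(\eta,J\subset M_\eta)$ with $J_1=s$. We claim that restriction to the closed locus $J\subset M$ is an isomorphism.

Stratify the complement by the first index $i$ with $J_i\not\subset M$. Note that $i\ge2$. Put $J'_j=J_j\cap M$ and $J'=J'_n$. Then $M_\eta/J=M/J'$ and $J'_i/J'_{i-1}=L^{n-i}(-x)$.

The pair $(\eta,J)$ is equivalent to the chain $J'_\bullet\subset M$ together with a class
$$\eta'\in\mathrm{Ext}^1(\mathcal O_x,J'_i)$$
whose image in $\mathrm{Ext}^1(\mathcal O_x,J'_i/J'_{i-1})$ is nonzero. Indeed, one recovers $M_\eta$ and the $J_j$ with $j\ge i$ by pushout.

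Fix $J'_\bullet$ and this image. Then $\eta'$ ranges over an affine space under $\mathrm{Ext}^1(\mathcal O_x,J'_{i-1})$, on which $\mathcal L_E(M/J')$ is constant. On this space only one term of $h$ varies, namely the class of $J_i/J_{i-2}$. It varies by the residue of an arbitrary simple polar part at $x$. So $h$ is a nonconstant affine function, and the integral vanishes. This proves the claim.

For a fixed flag $J\subset M$, the map $\eta\mapsto M_\eta/J$ is the quotient map
$$\mathrm{Ext}^1(\mathcal O_x,M)\to\big[\mathrm{Ext}^1(\mathcal O_x,M)/\mathrm{Ext}^1(\mathcal O_x,J)\big]=\mathcal Ext(\mathcal O_x,M/J).$$
It is an affine-space bundle of rank $n$. By (L2),
$$\int_\eta\mathcal L_E(M_\eta/J)\simeq E_x\otimes\mathcal L_E(M/J)[-2n].$$
The shift in (2) increases by $n$ when $d$ increases by one. This gives (9). ∎

### 7.2. The first Hecke functor

Put $B=b^*A[n+1]$. Let $\mathcal P=E[1]\boxtimes A$, a perverse sheaf. Let $\mathrm{pr}$ be the projection of $\mathcal H$, and $0$ its zero section. Lemma 8 says that $\mathrm{pr}_!B\simeq\mathcal P[-1]$.

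By Proposition 1, the Verdier dual of $A$ is the sheaf constructed from $E^\vee$ and the opposite exponential. Apply Lemma 8 to it and dualise. This gives $\mathrm{pr}_*B\simeq\mathcal P[1]$.

The sheaf $B$ is equivariant for scaling, so $\mathrm{pr}_*B\simeq0^*B$. We obtain a triangle
$$I^\circ(A)[n+1]\xrightarrow{\ c\ }\mathcal P[-1]\longrightarrow\mathcal P[1].$$
Hence $I^\circ(A)[n+1]$ lies in perverse degrees $0$ and $1$, and $c$ is an isomorphism on ${}^pH^1$.

The projectivisation of $\mathcal H$ is the Hecke correspondence. Integration along $\mathbb G_m$ gives a second triangle
$$H(A)[1]\longrightarrow I^\circ(A)[n+1]\xrightarrow{\ \mathrm{tr}\ }H(A).$$
Work over a quasi-compact open substack. If the lowest and highest perverse degrees of $H(A)[1]$ are $\alpha$ and $\alpha'$, then those of the middle term are $\alpha$ and $\alpha'+1$. So $H(A)[1]$ is perverse, and $\mathrm{tr}$ is an isomorphism on ${}^pH^1$.

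There is therefore a unique isomorphism on $U\times\mathrm{Bun}^+$
$$\iota:H(A)\xrightarrow{\sim}E\boxtimes A\qquad\text{with}\qquad\iota\circ\mathrm{tr}=c.$$

### 7.3. Symmetry

**Lemma 9.** *The iterate $\iota^{(2)}:HH(A)\simeq E\boxtimes E\boxtimes A$ is $S_2$-equivariant.*

*Proof.* The perverse sheaf $E\boxtimes E\boxtimes A[2]$ has no subobject supported on the diagonal. So we may work at points $x\ne y$.

We have $c^{(2)}=\iota^{(2)}\circ\mathrm{tr}^{(2)}$. By the second triangle above, applied twice, $\mathrm{tr}^{(2)}$ is an isomorphism on top perverse cohomology. It therefore suffices to describe $c^{(2)}$ and $\mathrm{tr}^{(2)}$ without ordering $x$ and $y$.

Their common source is the integral of $A(M_\eta)$ over those $\eta\in\mathrm{Ext}^1(\mathcal O_x\oplus\mathcal O_y,M)$ whose two components are nonzero. The map $\mathrm{tr}^{(2)}$ is the trace map along $\mathbb G_m^2$. After pullback to $\mathcal A^+$, the map $c^{(2)}$ is the following composite:

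1. extend by zero to all $\eta$;
2. restrict to flags $J\subset M$;
3. integrate along $\mathrm{Ext}^1(\mathcal O_x\oplus\mathcal O_y,J)$;
4. apply (L2) with $\Theta''=\mathcal O_x\oplus\mathcal O_y$.

In the last step, (L2) agrees with the iterate of its one-point versions. Indeed, they agree where the supports are disjoint, and the target is an intermediate extension from that locus.

These descriptions are symmetric in $x$ and $y$. Apart from the normalising shifts, all degrees involved are even. The Satake symmetry is the geometric interchange on the unshifted integrals. So no sign appears. ∎

Adjacent transpositions generate $S_a$, so every iterate $\iota^{(a)}$ is $S_a$-equivariant. Restriction to the diagonal gives an equivariant isomorphism
$$H_{\mathrm{Std}^{\otimes a}}(A)\simeq E^{\otimes a}\boxtimes A.$$
By Schur–Weyl duality, it commutes with every $GL_n$-endomorphism of $\mathrm{Std}^{\otimes a}$.

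Passing to direct summands defines natural isomorphisms $\iota_\rho$ on $\mathrm{Bun}^+$ for all polynomial representations $\rho$. Compatibility with the unit, composition, permutations and fusion holds for tensor powers by construction. It therefore holds for their summands.

### 7.4. Extension to all bundles

Fix $x_0\in U$. Let $\tau(M)=M(x_0)$ and $\delta=\det E_{x_0}$. The isomorphism $\iota_{\det}$ gives $\tau^*A\simeq\delta\otimes A$ on $\mathrm{Bun}^+$.

The increasing open substacks $\tau^{-m}\mathrm{Bun}^+$ exhaust $\mathrm{Bun}$. The sheaves $\delta^{-m}\otimes\tau^{m*}A$ on them glue to a perverse sheaf $A_E$ on $\mathrm{Bun}$.

The isomorphisms $\iota_\rho$ also glue, because compatibility with permutations says that they commute with $\iota_{\det}$. Finally, $H_{\det}$ is invertible at each point of $U$, and every representation of $GL_n$ is a polynomial one twisted by a power of $\det$. So the eigenstructure extends uniquely to all representations.

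### 7.5. Nonvanishing and irreducibility

Choose an effective divisor $Z$ on $U$ so large that $M=\mathcal V_n(Z)$ lies in $\mathrm{Bun}^+$. Let $s$ be the standard section. We compute the stalk $\mathcal K_E(M,s)$ from (2).

Map a flag $J$ to its Plücker coordinates $\det J_i\to\bigwedge^iM$. The fibres of this map consist of the flags with a given generic fibre. Let $M_i$ be the saturation of $J_i$, and let $Z_i$ be the zero divisor of $L^{n-i}\to M_i/M_{i-1}$. Then
$$Z_1=Z,\qquad\sum_i\deg Z_i=n\deg Z.$$

By (3), the integral over a fibre is a tensor product of the integrals in (L3). It vanishes unless $Z_1\le\dots\le Z_n$, which forces $Z_i=Z$ for all $i$.

In that case the $M_i(-Z)$ form a flag in $\mathcal V_n$. Since $\deg L\ge0$, we have $\mathrm{Hom}(L^{r-1},\mathcal V_r(-D))=0$ for every $r$. So this flag is the standard one.

Exactly one fibre therefore contributes. By (L3), its contribution is the line $\bigotimes_x(\det E_x)^{\otimes\operatorname{mult}_xZ}$. Hence $A_E\ne0$.

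The components of $\mathrm{Bun}$ are indexed by $d$. The Hecke property shows that nonvanishing in degree $d$ implies nonvanishing in degrees $d+1$ and $d-n$. So $A_E$ is nonzero on every component.

If $E$ is irreducible, then $\mathcal K_E$ is simple in each degree $d\ge0$, by (L1) and Proposition 1. So on each component of each $\tau^{-m}\mathrm{Bun}^+$, the sheaf $A_E$ is simple or zero. It follows that $A_E$ is simple on each component of $\mathrm{Bun}$. This proves Theorem A. ∎

## 8. The corollaries

*Proof of Corollary B.* Let $E$ be the dual of the parameter of the given representation, and choose $D$ as in Theorem A. Restore the Tate twists. The construction of $A$ and $\iota$ is defined over $\mathbb F_q$. The extension in §7.4 is unique as an eigensheaf, so it inherits the Weil structure.

Apply (4) with $T=\emptyset$. On $\mathrm{Bun}^+$, the trace function of $A_E$ is $c_1c_2^{\,d}\varphi$, where $\varphi$ is the nonzero cusp form in (4) and $c_1,c_2$ are nonzero constants.

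Let $Z$ be a nonzero effective rational divisor on $U$. Both functions are eigenfunctions for $M\mapsto M(Z)$, and repeated twisting moves any bundle into $\mathrm{Bun}^+$. So their eigenvalues agree, and the functions agree everywhere. ∎

*Proof of Corollary C.* Since $H^2(U,\mu_n)=0$, the given local system lifts to an $SL_n$-local system $E$. Choose $D$ as in Theorem A. The stack $\mathcal B=\mathrm{Bun}_{SL_n}(D)$ is the fibre over the origin of $\det:\mathrm{Bun}_n(D)\to\mathrm{Pic}_D$.

The tensor product map $\mathrm{Pic}_D\times\mathcal B\to\mathrm{Bun}_n(D)$ is a base change of multiplication by $n$ on $\mathrm{Pic}_D$. So it is étale, and its image is a union of components. For large $a$, the Abel–Jacobi map $U^a\to\mathrm{Pic}^a_D$ is surjective and generically smooth.

By the Hecke property for $\det$, the pullback of $A_E$ to $U^a\times\mathcal B$ is the pullback of $A_E|_{\mathcal B}$. Hence $A_E|_{\mathcal B}[-\dim\mathrm{Pic}_D]$ is nonzero and perverse.

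Hecke modifications for representations of $PGL_n$ preserve the determinant. So the eigenstructure restricts to $\mathcal B$. ∎
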